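\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\rho}{\varrho}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\gm}{\gamma}
\newcommand{\lm}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\varep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\z}{\zeta}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\essup}{\operatornamewithlimits{ess\,sup}}
\newcommand{\essinf}{\operatornamewithlimits{ess\,inf}}

\begin{document}
\title[Concentration of entropy dissipation]{Entropy solutions to multi-dimensional conservation laws: semicontinuity and concentration of dissipation}
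\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study where a bounded entropy solution to a scalar conservation law dissipates entropy. The flux is smooth and satisfies the non-degeneracy condition of Lions, Perthame and Tadmor.
In the first part, we record a De Giorgi type lemma for the semicontinuous envelopes of a solution, and we estimate the term that is discarded in Kruzhkov's doubling of variables.
In the second part, we combine the two to prove that in two space dimensions all dissipation takes place on the rectifiable jump set. For such fluxes, this settles in the plane the concentration problem left open by De Lellis, Otto and Westdickenberg.
In every dimension, we prove that the dissipation is carried by a set of Hausdorff codimension one.
\end{abstract}
\maketitle

\section{Introduction}
The admissible weak solutions to a scalar conservation law
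\begin{equation}\label{Eq:law}
u_t+\dvg_x f(u)=0\quad\text{ in an open set }\Om\subset\rr\times\rr^N
\end{equation}
are singled out by the sign of their {\it entropy dissipation}.
Put $n=N+1$, $z=(t,x)$ and $F(v)=(v,f(v))$, so that \eqref{Eq:law} reads $\dvg F(u)=0$.
Following Kruzhkov \cite{Kruzhkov}, a function $u\in L^\infty(\Om)$ is an {\it entropy solution} if, in the sense of distributions,
\begin{equation}\label{Eq:entropy}
\mu_v:=-\tfrac12\dvg\big[\operatorname{sgn}(u-v)\big(F(u)-F(v)\big)\big]\ge0\quad\text{ for every }v\in\rr.
\end{equation}
The Radon measure $\mu_v$ is the dissipation at the level $v$, and $\mu:=\int_\rr\mu_v\,\d v$ is the total dissipation.
If $\eta\in C^2(\rr)$ and $q'=\eta'F'$, then $-\dvg q(u)=\int_\rr\eta''(v)\mu_v\,\d v$.

When $u$ has bounded variation, the chain rule shows that $\mu$ lives on the shocks.
Bounded entropy solutions need not have bounded variation. Nevertheless, De Lellis, Otto and Westdickenberg \cite{DOW} proved that if $v\mapsto F'(v)\cdot\xi$ vanishes only on a null set for each $\xi\ne0$, then the {\it jump set}
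\[
J:=\Big\{z\in\Om:\ \limsup_{\rho\to0}\rho^{-N}\mu\big(B_\rho(z)\big)>0\Big\}
\]
has the following properties:
\begin{enumerate}
\item[(1)] $J$ is countably $\mathcal H^N$-rectifiable, with a unit normal $\mathbf n$;
\item[(2)] $u$ has vanishing mean oscillation at every point outside $J$;
\item[(3)] $u$ has strong one-sided traces $u^\pm$ at $\mathcal H^N$-a.e. point of $J$, and the restriction of $\dvg q(u)$ to $J$ is $\big(q(u^+)-q(u^-)\big)\cdot\mathbf n\,\mathcal H^N\llcorner J$.
\end{enumerate}
The question they left open, often called the concentration conjecture (see also \cite{COW,Silvestre}), is whether
\begin{equation}\label{Eq:conj}
\mu(\Om\setminus J)=0.
\end{equation}

For $N=1$ the answer is affirmative. This is due to De Lellis and Rivi\`ere \cite{DR} under an assumption on the inflection points of $f$, and to Bianchini and Marconi \cite{BM} for all smooth fluxes; see \cite{Marconi} for solutions to Burgers' equation with finite entropy production.
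For $N\ge2$, the closest result known to me is that of Silvestre \cite{Silvestre}: $u$ is continuous at every point outside $J$, and $\mu$ vanishes outside the {\it closure} of $J$. See also \cite{BBM} for continuous solutions.
Shocks may be dense, however, and then this does not even exclude that $\mu$ has an absolutely continuous part.

Throughout this note we assume that
\begin{equation}\label{Eq:finite-type}
f\in C^\infty(\rr;\rr^N)\quad\text{ and }\quad f''(v),\,f'''(v),\dots\text{ span }\rr^N\text{ for every }v.
\end{equation}
For smooth fluxes this is equivalent to the condition of Lions, Perthame and Tadmor \cite{LPT}, which is also the one used in \cite{Silvestre}: on each bounded interval, $|\{v:|F'(v)\cdot\xi|\le\delta\}|\le C\delta^\alpha$ for some $C,\alpha>0$, all $\delta>0$ and all unit vectors $\xi$.
The prototype is the multi-dimensional Burgers equation, $f(v)=(v^2,\dots,v^{N+1})$.

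The {\bf first part} (Section~\ref{S:2}) prepares two tools.
The first one follows the point of view of Liao \cite{Liao}, who showed for elliptic and parabolic equations that the semicontinuous representative of a supersolution is governed by a De Giorgi type lemma alone. What matters there is that the critical density $\nu$ does not depend on the radius; the argument becomes quantitative when $\nu$ is a power of the level.
We use this principle in the following form. If a level $v$ lies between the lower and the upper semicontinuous envelopes of $u$ at $z$, then both $[u>v-M]$ and $[u<v+M]$ fill a portion $cM^\kappa$ of {\it every} ball centered at $z$.
For conservation laws, De Giorgi's method and the envelopes were introduced earlier by Silvestre \cite{Silvestre}, and no novelty is claimed for the lemma.
The second tool is a bound for the non-negative term that is dropped in Kruzhkov's proof of the $L^1$ contraction. Roughly, it says that in a small region almost no entropy is dissipated at the values which $u$ takes in that region.

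The {\bf second part} (Section~\ref{S:3}) contains the results, Theorems~\ref{Thm:2D} and \ref{Thm:ND}. For every bounded entropy solution, under \eqref{Eq:finite-type},
\begin{align*}
N=2\quad&\implies\quad\mu\text{ is concentrated on }J;\\
N\text{ arbitrary}\quad&\implies\quad\mu\text{ is concentrated on a set of Hausdorff dimension at most }N.
\end{align*}
To my knowledge, the former is the first proof of \eqref{Eq:conj} in more than one space dimension, and the latter is new for all $N\ge2$. Whether \eqref{Eq:conj} itself holds for $N\ge3$ is not decided here; see Remark~\ref{Rmk:split}.

Here is the idea. Suppose that $\mu_v$ charges the set of continuity points of $u$. Around a typical such point we find an ellipsoid, intrinsically scaled to the oscillation of $u$, in which $\mu_v$ is nearly as large as this oscillation allows.
By the second tool, $u$ then almost avoids an interval of values around $v$, which we call a {\it gap}.
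By the first tool, $u$ takes values on both sides of the gap in each smaller concentric ellipsoid.
The interface between the two sides dissipates entropy at the levels inside the gap, and so the gap is reproduced at the next scale.
For $N=2$ the losses in its width are summable, which contradicts continuity. For larger $N$ the width may decay, but more slowly than any power of the radius.

\section{Semicontinuous envelopes and Kruzhkov's remainder}\label{S:2}
In this section $n\ge2$, $K\ge1$, and $F:\rr\to\rr^n$ is any smooth map such that, for some integer $m$ and some $C_o,C_1>0$,
\begin{equation}\label{Eq:struc}
\sum_{i=1}^m|F^{(i)}(w)\cdot\xi|\ge C_o|\xi|,\qquad\sum_{i=1}^{m+1}|F^{(i)}(w)|\le C_1
\qquad\text{for }|w|\le K+1,\ \xi\in\rr^n.
\end{equation}
By compactness, \eqref{Eq:finite-type} implies \eqref{Eq:struc} for every $K$.
We call $\{n,m,K,C_o,C_1\}$ the {\it data}; the letters $\gm$ and $c$ stand for positive constants depending only on them.
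A {\it solution} is a Borel function $u$ with $|u|\le K$ that satisfies \eqref{Eq:entropy}. This notion is invariant under translations and dilations of $z$.
We write $A=F'$, and $\chi_w$ for the characteristic function of $[u>w]$.

Taking $v=\pm K$ in \eqref{Eq:entropy} gives $\dvg F(u)=0$, and hence $\mu_v=0$ for $|v|\ge K$.
Consequently, for $\vp\in C^1_o(\Om)$,
\begin{equation}\label{Eq:g}
\begin{aligned}
g_\vp(v):=\int\vp\,\d\mu_v&=\int_{[u>v]}\big(F(u)-F(v)\big)\cdot D\vp\,\d z\\
&=\int_v^\infty A(w)\cdot\Big(\int\chi_wD\vp\,\d z\Big)\d w.
\end{aligned}
\end{equation}
This is the kinetic formulation $A(v)\cdot D\chi_v=\partial_v\mu_v$ of \cite{LPT}. It shows that
\begin{equation}\label{Eq:energy}
|g_\vp(v)|\le\gm\int_{[u>v]}|D\vp|\,\d z,\qquad|g_\vp(v)-g_\vp(w)|\le\gm\|D\vp\|_{L^1}|v-w|.
\end{equation}
In particular, $\mu_v(B_\rho(z))\le\gm\rho^{n-1}$ whenever $B_{2\rho}(z)\subset\Om$.
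Moreover, $(z,v)\mapsto\mu_v(z+E)$ is lower semicontinuous for every open set $E$, so the integrals of such quantities below are well defined.

The semicontinuous envelopes of $u$ are
\[
u_*(z):=\lim_{\rho\to0}\essinf_{B_\rho(z)}u,\qquad u^*(z):=\lim_{\rho\to0}\essup_{B_\rho(z)}u.
\]
If $u<v$ a.e. or $u>v$ a.e. in a ball, then $\mu_v$ vanishes there by \eqref{Eq:g}. Therefore
\begin{equation}\label{Eq:support}
u_*\le v\le u^*\quad\text{ on the support of }\mu_v.
\end{equation}

\subsection{A De Giorgi type lemma}
The next lemma is a form of the local estimate in \cite{Silvestre}. Since the dependence of the constants is essential for us, we give a proof.
As in \cite{SS}, we rely on Serre's inequality \cite{Serre}: if $S$ is a bounded, compactly supported field of symmetric, non-negative $n\times n$ matrices whose row-wise divergence is a finite measure, then
\begin{equation}\label{Eq:Serre}
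\int_{\rr^n}(\det S)^{\frac1{n-1}}\,\d z\le\gm(n)\big[|\dvg S|(\rr^n)\big]^{\frac n{n-1}}.
\end{equation}

\begin{lemma}\label{Lm:DG}
Let $u$ be a solution in $B_\rho(z)$, $k\in\rr$ and $M\in(0,1]$. There is $c_o\in(0,1)$ depending only on the data such that, with $\kappa=(2m-1)n$ and $\nu(M)=c_oM^\kappa$,
\[
|[u>k]\cap B_\rho(z)|\le\nu(M)|B_\rho|\quad\implies\quad u\le k+\tfrac12M\ \text{ a.e. in }B_{\frac12\rho}(z).
\]
\end{lemma}
\begin{proof}
We may assume $z=0$, $\rho=1$ and $|k|\le K$. First note that for any interval $I\subset[-K-1,K+1]$ with $|I|\le1$,
\begin{equation}\label{Eq:Gram}
\int_I(A(w)\cdot\xi)^2\,\d w\ge c|I|^{2m-1}|\xi|^2.
\end{equation}
Indeed, on a subinterval of length $\ell$, the Taylor polynomial of degree $m-1$ of $A\cdot\xi$ has quadratic mean at least $c\ell^{m-1}|\xi|$ by \eqref{Eq:struc}, while the remainder is at most $\gm\ell^m|\xi|$. It suffices to let $\ell$ be a small fixed multiple of $|I|$.

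For $i\ge0$ set
\[
k_i=k+\tfrac12M(1-2^{-i}),\qquad\rho_i=\tfrac12+2^{-i-1},\qquad Y_i=|[u>k_i]\cap B_{\rho_i}|.
\]
Take $\z\in C_o^1(B_{\rho_i};[0,1])$ equal to $1$ in $B_{\rho_{i+1}}$, with $|D\z|\le\gm2^i$. Take also $\psi\in C^1_o((k_i,k_{i+1});[0,1])$ equal to $1$ on the middle third, with $\int|\psi'|\le2$. Define
\[
S_o=\int\psi(w)\,A(w)\otimes A(w)\,\chi_w\,\d w,\qquad S=\z S_o.
\]
By \eqref{Eq:g}, $\dvg S=S_oD\z-\z\int(\psi A)'(w)\mu_w\,\d w$. Since $S_o=0$ on $[u\le k_i]$, the first inequality in \eqref{Eq:energy} yields $|\dvg S|(\rr^n)\le\gm2^iY_i$.
On $[u>k_{i+1}]\cap B_{\rho_{i+1}}$, all eigenvalues of $S$ are at least $c(2^{-i}M)^{2m-1}$ by \eqref{Eq:Gram}. Thus \eqref{Eq:Serre} gives
\[
Y_{i+1}\le\gm b^iM^{-\frac\kappa{n-1}}Y_i^{1+\frac1{n-1}}
\]
with $b>1$ depending only on the data. By \cite[Chapter~I, Lemma~4.1]{DB}, $Y_i\to0$ provided $Y_0\le cM^\kappa$.
\end{proof}

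Since $\nu$ does not depend on $\rho$, the argument of \cite[Theorem~2.1]{Liao} turns information on the envelopes at one point into measure information at all scales.

\begin{proposition}\label{Prop:density}
Let $u$ be a solution in $\Om$ and $u_*(z)\le v\le u^*(z)$. Then for every $M\in(0,1]$ and every ball $B_\rho(z)\subset\Om$,
\[
|[u>v-M]\cap B_\rho(z)|>\nu(M)|B_\rho|,\qquad|[u<v+M]\cap B_\rho(z)|>\nu(M)|B_\rho|.
\]
\end{proposition}
\begin{proof}
If the first inequality failed, Lemma~\ref{Lm:DG} would give $u^*(z)\le v-\frac12M$. For the second one, consider $-u$, which is a solution for the flux $-F(-\,\cdot)$.
\end{proof}

\begin{remark}\label{Rmk:cont}
If $u_*(z)<u^*(z)$, apply Proposition~\ref{Prop:density} to $v=u_*(z)$ and to $v=u^*(z)$, with $M$ small. It follows that the mean oscillation of $u$ does not vanish at $z$. By property (2) of the jump set, $u_*=u^*$ in $\Om\setminus J$. This is the continuity theorem of \cite{Silvestre}.
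\end{remark}

\subsection{The remainder in the doubling of variables}
We need the regularizing effect of \cite{LPT}, in a local form with uniform constants. We recall the standard proof by velocity averaging.

\begin{lemma}\label{Lm:LPT}
There is $s\in(0,1)$ depending only on the data such that every solution in $B_2$ satisfies
\[
\int_{B_1}|u(z+h)-u(z)|\,\d z\le\gm|h|^s\quad\text{ for }|h|\le\tfrac12.
\]
\end{lemma}
\begin{proof}
Let $\z\in C_o^\infty(B_2;[0,1])$ equal $1$ in $B_{3/2}$ and put $V=\z(u+K)=\int_{-K}^K\z\chi_v\,\d v$. We have
\begin{equation}\label{Eq:kin}
A(v)\cdot D(\z\chi_v)=\partial_v(\z\mu_v)+\chi_vA(v)\cdot D\z.
\end{equation}
Let $\Delta_R$, $R\ge1$, be a Littlewood--Paley projection with real, even symbol $\phi(\xi/R)$. Let $\beta\in C_o^\infty(-1,1)$ be even and equal to $1$ near $0$, and let $\delta\in(0,1]$. Split
\[
\Delta_R^2=\mathcal M_v+\mathcal N_v\,A(v)\cdot D,\quad\text{ where $\mathcal M_v$ has the symbol }\ \phi^2\Big(\frac\xi R\Big)\beta\Big(\frac{A(v)\cdot\xi}{\delta R}\Big).
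\]
By \eqref{Eq:struc} and van der Corput's sublevel estimate, for fixed $\xi$ this symbol vanishes for all $v\in[-K,K]$ outside a set of measure $\gm\delta^\alpha$, where $\alpha=1/(m-1)$. Hence $\|\int_{-K}^K\mathcal M_v(\z\chi_v)\,\d v\|_{L^2}\le\gm\delta^{\alpha/2}$ by Plancherel's theorem.
As functions of $\xi/R$, the symbols of $\mathcal N_v$ and $\partial_v\mathcal N_v$ are supported in a fixed annulus and have $C^{n+1}$ norms at most $\gm R^{-1}\delta^{-n-3}$. The same bound therefore holds for the $L^1$ norms of their kernels.
Now use \eqref{Eq:kin}, integrate by parts in $v$, and recall \eqref{Eq:energy}, $\mu_{\pm K}=0$ and $|V|\le2K$. We obtain
\[
\|\Delta_RV\|_{L^2}^2=\int_{-K}^K\big\langle\Delta_R^2(\z\chi_v),V\big\rangle\,\d v\le\gm\delta^{\frac\alpha2}+\gm R^{-1}\delta^{-n-3}.
\]
Choosing $\delta=R^{-1/(n+4)}$ gives $\|V\|_{H^s}\le\gm$ for some $s\in(0,1)$, and the claim follows.
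\end{proof}

The next estimate comes from comparing $u$ with its own translates by the method of \cite{Kruzhkov}, while keeping the dissipation. Terms of this kind also appear in Perthame's proof of uniqueness \cite{Perthame}. It will be important that the constant does not depend on the shape of the ellipsoid.

\begin{proposition}\label{Prop:remainder}
Let $u$ be a solution in $\Om$ and let $U\Subset\Om$ be open. There exist $C,T_o>0$ such that for every $T\le T_o$ and every open ellipsoid $E\subset B_T$ centered at the origin,
\[
\int_U\mu_{u(z')}(z'+E)\,\d z'\le CT^s|E|.
\]
\end{proposition}
\begin{proof}
Let $Q(a,b)=\operatorname{sgn}(a-b)(F(a)-F(b))$, which is symmetric in $a$ and $b$.
Choose $\z\in C_o^\infty(\Om;[0,1])$ equal to $1$ in $U$, and $\vartheta\in C_o^\infty(2E;[0,1])$ equal to $1$ in $E$.
If $T_o$ is small, $\Psi(z,z')=\z(z')\vartheta(z-z')$ is compactly supported in $\Om\times\Om$.
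Apply \eqref{Eq:entropy} in the variable $z$ with $v=u(z')$, and in the variable $z'$ with $v=u(z)$. Integrating in the other variable and adding, we get
\begin{align*}
&2\iint\Psi(z,z')\,\d\mu_{u(z')}(z)\,\d z'+2\iint\Psi(z,z')\,\d\mu_{u(z)}(z')\,\d z\\
&\qquad=\iint Q\big(u(z),u(z')\big)\cdot D\z(z')\,\vartheta(z-z')\,\d z\,\d z'\\
&\qquad\le C\int_{2E}\int_{\operatorname{supp}\z}|u(z'+h)-u(z')|\,\d z'\,\d h\le CT^s|E|.
\end{align*}
The last step is Lemma~\ref{Lm:LPT}, applied in finitely many balls. Both terms on the left are non-negative, and the first one dominates the integral to be estimated.
\end{proof}

\section{Concentration of dissipation}\label{S:3}
We return to \eqref{Eq:law} under the assumption \eqref{Eq:finite-type}, and introduce the Wronskian
\[
W(v):=\det\big(F'(v),\dots,F^{(n)}(v)\big).
\]
Its zeros are isolated. Indeed, given $v_o$, by \eqref{Eq:finite-type} there is a basis of $\rr^n$ in which the components of $F'$ vanish at $v_o$ to finite and distinct orders $0\le k_1<\dots<k_n$. The leading term of $W$ at $v_o$ is then a non-zero multiple of $\prod_{i<l}(k_l-k_i)\,(v-v_o)^{\sum k_i-n(n-1)/2}$.

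\begin{theorem}\label{Thm:2D}
Let $N=2$, let $f$ satisfy \eqref{Eq:finite-type}, and let $u$ be a bounded entropy solution to \eqref{Eq:law} in $\Om$.
Then $\mu_v(\Om\setminus J)=0$ for every $v$ with $W(v)\neq0$. In particular, $\mu(\Om\setminus J)=0$, and for every $\eta\in C^2(\rr)$ and $q'=\eta'F'$,
\[
\dvg q(u)=\big(q(u^+)-q(u^-)\big)\cdot\mathbf n\ \mathcal H^2\llcorner J\quad\text{ in }\Om.
\]
\end{theorem}

In arbitrary dimension we consider the following Borel set, which contains $J$:
\[
\Sigma:=\Big\{z\in\Om:\ \limsup_{\rho\to0}\rho^{-N-\varep}\mu\big(B_\rho(z)\big)=\infty\ \text{ for every }\varep>0\Big\}.
\]
By the density theorem \cite[Theorem~6.9]{Mattila}, $\mathcal H^{N+\varep}(\Sigma)=0$ for every $\varep>0$.

\begin{theorem}\label{Thm:ND}
Let $N\ge1$, let $f$ satisfy \eqref{Eq:finite-type}, and let $u$ be a bounded entropy solution to \eqref{Eq:law} in $\Om$.
Then $\mu_v(\Om\setminus\Sigma)=0$ for every $v$ with $W(v)\neq0$.
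In particular, $\mu$ is concentrated on a set of Hausdorff dimension at most $N$, and it is singular with respect to the Lebesgue measure.
\end{theorem}

\begin{remark}
The dimension $N$ cannot be lowered unless $\mu=0$, because $\mu$ vanishes on $\mathcal H^N$-null sets by \eqref{Eq:energy}.
\end{remark}

In both theorems, the last sentence follows from the assertion on $\mu_v$ by integration in $v$, together with property (3) of the jump set in the case of Theorem~\ref{Thm:2D}. Hence from now on we fix one level $v$ with $W(v)\ne0$.

\subsection{Intrinsic scaling}\label{S:3:1}
Subtracting constants from $u$ and $F$, we may assume $v=0$ and $F(0)=0$.
A linear change of variables $z=\mathcal Lz'$ replaces $F$ by $\mathcal L^{-1}F$. It transports the measures $\mu_w$, up to a constant factor, and the sets $J$ and $\Sigma$. Choosing $\mathcal Le_i=F^{(i)}(0)/i!$, we may thus assume
\[
F(w)=\Gamma(w)+O(|w|^{n+1}),\qquad\Gamma(w):=(w,w^2,\dots,w^n).
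\]
We use the scaling of the multi-dimensional Burgers equation (cf. \cite{Silvestre,SS}). For $\lm\in(0,1]$ and $T>0$, put
\[
\Lambda_{\lm,T}=T\operatorname{diag}(1,\lm,\dots,\lm^{n-1}),\qquad E_{\lm,T}(z)=z+\Lambda_{\lm,T}B_1\subset B_T(z).
\]
These ellipsoids increase with $\lm$ and with $T$. By \eqref{Eq:g}, the function
\begin{equation}\label{Eq:rescale}
\tilde u(y)=\lm^{-1}u(z+\Lambda_{\lm,T}\,y)
\end{equation}
is an entropy solution for the flux $F^\lm$ with components $F^\lm_i(w)=\lm^{-i}F_i(\lm w)$, and its dissipation measures are
\begin{equation}\label{Eq:rescale-mu}
\tilde\mu_w(X)=\frac{T}{\lm\det\Lambda_{\lm,T}}\,\mu_{\lm w}(z+\Lambda_{\lm,T}X).
\end{equation}
As $\lm\to0$, we have $F^\lm\to\Gamma$ locally uniformly with all derivatives.

A number will be called {\it dyadic} if it is an integer power of $2$.
Fix $\frac13<w_1<\dots<w_n<\frac23$. The vectors $\Gamma'(w_i)$ form a basis of $\rr^n$, and so do the vectors $\Gamma'(-w_i)$.
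Hence there is a dyadic $L=L(n)\ge4$ such that, for either sign, any two points of $B_3$ are joined within $B_L$ by a polygon whose successive sides are parallel to $\Gamma'(\pm w_n),\dots,\Gamma'(\pm w_1)$. For the rescaled solutions we shall use the bound
\[
K:=(8L)^2.
\]
There is $\lm_o>0$ such that the fluxes $F^\lm$ with $\lm\le\lm_o$ satisfy \eqref{Eq:struc} with this $K$, with $m=n$, and with constants independent of $\lm$. We will decrease $\lm_o$ finitely many times.
In what follows, $\nu(M)=c_oM^\kappa$ refers to these fluxes, whereas $s$ is the exponent in Proposition~\ref{Prop:remainder} for the original solution $u$. The constants $\gm$ and $c$ never depend on $\lm$, on $T$ or on the solution.

The next lemma says that oscillation forces dissipation at some nearby levels. Its proof adapts the Liouville theorem for non-dissipative solutions in \cite{DOW}.

\begin{lemma}\label{Lm:Liouville}
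If $\lm_o$ is small enough, there is $c>0$ with the following property. Let $\lm\le\lm_o$, and let $\tilde u$ be an entropy solution for $F^\lm$ in $B_L$ such that
\[
|\tilde u|\le K,\qquad\tilde u_*(0)=\tilde u^*(0)=0,\qquad\essup_{B_2}|\tilde u|>1.
\]
Then $\int_{-K}^K\tilde\mu_w(B_L)\,\d w\ge c$.
\end{lemma}
\begin{proof}
Otherwise there are such solutions $u_l$, with parameters $\lm$ tending to $0$, whose total dissipation in $B_L$ tends to $0$.
Suppose that $\essup_{B_2}u_l>1$ along a subsequence. The other case is symmetric, with $-w_i$ in place of $w_i$.
Then $u_l^*\ge1$ at some point of $B_2$. Proposition~\ref{Prop:density}, applied at that point and at the origin, gives
\[
|[u_l>\tfrac34]\cap B_3|\ge\nu(\tfrac14)|B_1|,\qquad|[u_l<\tfrac14]\cap B_3|\ge\nu(\tfrac14)|B_1|.
\]
By Lemma~\ref{Lm:LPT}, a subsequence converges a.e. in $B_L$ to some $\bar u$. Both $[\bar u\ge\frac34]$ and $[\bar u\le\frac14]$ have positive measure in $B_3$.

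Passing to the limit in \eqref{Eq:g}, we see that $\bar u$ is an entropy solution for $\Gamma$ all of whose functions $g_\vp$ vanish identically. Differentiating \eqref{Eq:g} from the right gives $\Gamma'(w)\cdot D\chi_{[\bar u>w]}=0$ in $B_L$ for every $w$.
Thus, if $y$ is a point of density of $[\bar u>w]$, so is every point of $B_L$ on the line through $y$ parallel to $\Gamma'(w)$.
Start from a point of density of $[\bar u>w_n]$ in $B_3$ and follow the polygons above, using $[\bar u>w_i]\subset[\bar u>w_{i-1}]$ at the vertices.
It follows that every point of $B_3$ is a point of density of $[\bar u>w_1]$. This is impossible, since $w_1>\frac14$.
\end{proof}

\subsection{Selection of a scale}\label{S:3:2}
Put $\lm_j=K^{-j}$ and $\sigma=\frac12s$.

\begin{proposition}\label{Prop:scale}
For $\mu_0$-a.e. $z\in\Om\setminus J$ there are infinitely many $j$ such that, for some $T>0$, the function $\tilde u$ in \eqref{Eq:rescale} with $\lm=\lm_j$ satisfies
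\begin{align}
&|\tilde u|\le K\ \text{ a.e. in }B_2,\qquad\tilde u_*(0)=\tilde u^*(0)=0;\label{Eq:a}\\
&\tilde\mu_0(B_{\frac12})\ge cj^{-3};\label{Eq:b}\\
&r^{1-2n}\int_{B_r}\tilde\mu_{\tilde u(y)}(B_r)\,\d y\le(2^{-j}r)^\sigma\quad\text{ for all dyadic }r\le1;\label{Eq:c}\\
&\fint_{-2^{-i}K}^{2^{-i}K}\tilde\mu_w(B_r)\,\d w\le(j+i)^3\tilde\mu_0(B_r)\quad\text{ for all }r\le1,\ i=0,1,2,\dots\label{Eq:d}
\end{align}
\end{proposition}
\begin{proof}
It suffices to consider points of a compact set $Z\subset\Om$. Fix an open set $U$ with $Z\subset U\Subset\Om$.
We consider only large $j$ and radii $T\le\lm_{j-1}^{1/2}$, so that all ellipsoids below that are centered in $Z$ lie in $U$.
The letter $C$ denotes constants that may depend on $u$, $F$, $Z$ and $U$, but not on $i$, $j$ or $T$.

{\it Step 1. Exceptional sets.}
For fixed $j$, a single linear map turns all the ellipsoids $E_{\lm_j,T}(z)$ into balls. Hence, by Besicovitch's covering theorem, for any finite measure $\omega\ge0$ and any $H>0$,
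\begin{equation}\label{Eq:weak}
\mu_0\Big(\Big\{z\in Z:\ \omega\big(E_{\lm_j,T}(z)\big)>H\mu_0\big(E_{\lm_j,T}(z)\big)\text{ for some }T\Big\}\Big)\le\frac{\gm(n)}H\,\omega(U).
\end{equation}
We apply this to two families of measures on $U$. The first one is
\[
\omega_{j,i}=\fint_{-2^{-i}K\lm_j}^{2^{-i}K\lm_j}\mu_w\,\d w,\qquad i=0,1,2,\dots
\]
Here $\omega_{j,i}(U)\le C$ by \eqref{Eq:energy}, and we take $H=(j+i)^3$. The second one is
\[
\d\omega'_{j,T}(z')=\frac{\mu_{u(z')}\big(E_{\lm_j,2T}(z')\big)}{|E_{\lm_j,T}|}\,\d z',\qquad T\le\lm_{j-1}^{1/2}\ \text{ dyadic}.
\]
Here $\omega'_{j,T}(U)\le CT^{2\sigma}$ by Proposition~\ref{Prop:remainder}, and we take $H=T^\sigma$.
The union $X_j$ of all the resulting sets in \eqref{Eq:weak} satisfies
\[
\mu_0(X_j)\le Cj^{-2}+C\lm_{j-1}^{\sigma/2}.
\]

Next, let $R=\lm_j^{1/2}$, and let $G_j$ be the set of $z\in Z$ such that $|u|\le\lm_j$ a.e. in $E_{\lm_j,R}(z)$. For such $z$, \eqref{Eq:rescale-mu} and \eqref{Eq:energy} give
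\[
\mu_0\big(E_{\lm_j,R/2}(z)\big)\le\gm\frac{\lm_j}R\,|E_{\lm_j,R/4}|.
\]
Choose a maximal disjoint family of ellipsoids $E_{\lm_j,R/4}(z)$ with $z\in G_j$. Their doubles cover $G_j$, and so $\mu_0(G_j)\le\gm\lm_j^{1/2}|U|$.

By the Borel--Cantelli lemma, $\mu_0$-a.e. $z\in Z\setminus J$ lies outside $X_j\cup G_j$ for all large $j$. By \eqref{Eq:support} and Remark~\ref{Rmk:cont}, we may also assume $u_*(z)=u^*(z)=0$. Fix such a point.

{\it Step 2. A stopping radius.}
Let $T_j$ be the largest dyadic number such that
\[
T_j\le\lm_j^{1/2}=(8L)^{-j}\quad\text{ and }\quad|u|\le\lm_j\ \text{ a.e. in }E_{\lm_j,T_j}(z).
\]
It exists because $u_*(z)=u^*(z)=0$. For large $j$ we have $z\notin G_j$, that is, $T_j<\lm_j^{1/2}$. By maximality,
\begin{equation}\label{Eq:stop}
\essup_{E_{\lm_j,2T_j}(z)}|u|>\lm_j.
\end{equation}
Moreover, $T_{j-1}\ge4LT_j$ for infinitely many $j$. Otherwise $(4L)^jT_j$ would eventually increase, whereas it is at most $2^{-j}$.

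Take a large $j$ of this kind and put $T=2LT_j$. Then $E_{\lm_j,2T}(z)\subset E_{\lm_{j-1},T_{j-1}}(z)$, where $|u|\le K\lm_j$ a.e. This proves \eqref{Eq:a}.
Since $z\notin X_j$, the first family of measures gives \eqref{Eq:d}.
By \eqref{Eq:stop}, Lemma~\ref{Lm:Liouville} applies to $y\mapsto\tilde u(y/2L)$ and yields $\int_{-K}^K\tilde\mu_w(B_{1/2})\,\d w\ge c$. Together with \eqref{Eq:d} for $i=0$, this proves \eqref{Eq:b}.

Finally, let $r\le1$ be dyadic. If $z'\in E_{\lm_j,rT}(z)$, then $E_{\lm_j,rT}(z)\subset E_{\lm_j,2rT}(z')$. Hence the measure $\omega'_{j,rT}$ gives
\[
\fint_{B_r}\tilde\mu_{\tilde u(y)}(B_r)\,\d y\le(rT)^\sigma\tilde\mu_0(B_r)\le\gm(rT)^\sigma r^{n-1},
\]
where the last step uses \eqref{Eq:a} and \eqref{Eq:energy}. Since $T\le(8L)^{1-j}$, we obtain \eqref{Eq:c} for large $j$.
\end{proof}

\subsection{Gaps}\label{S:3:3}
For the rest of the paper, $z$, $j$, $\lm=\lm_j$, $T$ and $\tilde u$ are as in Proposition~\ref{Prop:scale}. We shall require $j$ to be large, by an amount that does not depend on the radius $r$ below.

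For dyadic $r\le1$, put $u_r(y)=\tilde u(ry)$ and $\delta(r)=(2^{-j}r)^\sigma$. All level sets of $u_r$ are understood within $B_1$.
Let $\vp\in C_o^\infty(B_1;[0,1])$, and let $g_\vp\ge0$ be the function \eqref{Eq:g} associated with $u_r$. Since $g_\vp(w)\le r^{1-n}\tilde\mu_w(B_r)$, \eqref{Eq:c} gives
\begin{equation}\label{Eq:Cheb}
\int_{B_1}g_\vp\big(u_r(y)\big)\,\d y\le\delta(r).
\end{equation}
We compare $g_\vp$ with the function
\[
P_\vp(w):=g_\vp(0)-\bb_\vp\cdot F^\lm(w),\qquad\bb_\vp:=\int_{[u_r>0]}D\vp\,\d y.
\]
If $-K\le a<0<b\le K$ and $w\in(a,b)$, the sets $[u_r>w]$ and $[u_r>0]$ differ only within $[a<u_r<b]$. Thus, by the last expression in \eqref{Eq:g},
\begin{equation}\label{Eq:approx}
\sup_{[a,b]}|g_\vp-P_\vp|\le\gm\|D\vp\|_{L^2}\,\big|[a<u_r<b]\big|^{\frac12}.
\end{equation}

We say that $u_r$ {\it has the gap} $M\in(0,1]$ if
\[
\big|[|u_r|<M]\big|\le\delta(r)^{\frac12}.
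\]
Fix a radially non-increasing $\vp_o\in C_o^\infty(B_1;[0,1])$ that equals $1$ in $B_{1/2}$.

\begin{lemma}\label{Lm:first-gap}
If $j$ is large, then $u_1$ has the gap $j^{-4}$.
\end{lemma}
\begin{proof}
By \eqref{Eq:b}, $g_{\vp_o}(0)\ge cj^{-3}$. By \eqref{Eq:energy}, $g_{\vp_o}\ge\frac12cj^{-3}$ on $(-j^{-4},j^{-4})$. Then \eqref{Eq:Cheb} gives $|[|u_1|<j^{-4}]|\le\gm j^3\,2^{-\sigma j}\le2^{-\sigma j/2}$.
\end{proof}

The De Giorgi type lemma now prevents $P_\vp$ from being nearly constant for all $\vp$, no matter how small $r$ is.

\begin{lemma}\label{Lm:phases}
Suppose that $u_r$ has the gap $M$, and that $\delta(r)^{1/2}\le\bar\nu:=\frac12\nu(M)|B_{1/2}|$. Then
\begin{equation}\label{Eq:phases}
|[u_r\ge M]\cap B_{\frac12}|>\bar\nu,\qquad|[u_r\le-M]\cap B_{\frac12}|>\bar\nu,
\end{equation}
and there is $\vp\in C_o^\infty(B_{1/2};[0,1])$ with $\|D\vp\|_{L^2}\le2$ and $|\bb_\vp|\ge cM^\kappa$.
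\end{lemma}
\begin{proof}
By \eqref{Eq:a}, Proposition~\ref{Prop:density} applies to $u_r$ at the origin with $v=0$ and $\rho=\frac12$. Removing the set $[|u_r|<M]$ gives \eqref{Eq:phases}.

Consequently, the characteristic function $\chi$ of $[u_r>0]$ has distance at least $c\bar\nu^{1/2}$ from the constants in $L^2(B_{1/2})$.
By Ne\v cas' inequality \cite[Chapter~I, \S2]{GR}, this distance is at most $\gm\|D\chi\|_{H^{-1}(B_{1/2})}$.
So there is $\psi\in H^1_o(B_{1/2})$ with
\[
\|D\psi\|_{L^2}\le1,\qquad\Big|\int\chi D\psi\,\d y\Big|\ge c_1\bar\nu^{\frac12},
\]
where $c_1=c_1(n)>0$. Passing to $\psi_+$ or $\psi_-$ and halving $c_1$, we may assume $\psi\ge0$. For $H\ge1$, the inequalities of Chebyshev and Poincar\'e give
\[
\Big|\int\chi D(\psi-H)_+\,\d y\Big|\le|[\psi>H]|^{\frac12}\le\frac\gm H.
\]
Let $H$ be a large fixed multiple of $\bar\nu^{-1/2}$. Then $\vp=\min\{\psi/H,1\}$ satisfies $|\int\chi D\vp\,\d y|\ge c\bar\nu$. It remains to approximate $\vp$ in $H^1_o(B_{1/2})$ by test functions with values in $[0,1]$.
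\end{proof}

\subsection{Two space dimensions}\label{S:3:4}
Let $n=3$. A non-zero cubic polynomial that is non-negative on an interval and vanishes at both ends has no zero in between. We need a stable version of this fact.

\begin{lemma}\label{Lm:cubic}
Let $n=3$, let $\lm\le\lm_o$ with $\lm_o$ small enough, and let $P=p_o-\bb\cdot F^\lm$ with $p_o\in\rr$, $\bb\in\rr^3$. Suppose that $-K\le a<b\le K$, $\varep>0$ and
\[
P\ge-\varep\ \text{ on }[a,b],\qquad P(a)\le\varep,\qquad P(b)\le\varep.
\]
Then for all $\tau\in(0,1]$ and $w\in[a+\tau,b-\tau]$,
\[
\max\{P(w)+\varep,\,2\varep\}\ge c|\bb|\tau^4.
\]
\end{lemma}
\begin{proof}
Denote the left-hand side by $H$. The function $P+\varep$ is non-negative on $[a,b]$ and at most $H$ at $a$, $w$ and $b$. Also $|P''|\le\gm|\bb|$.
For $0<h\le\tau$, Taylor's formula at $w\pm h$ therefore gives
\[
|P'(w)|\le X:=\frac Hh+\gm|\bb|h.
\]
The divided differences $P[a,w]$ and $P[w,b]$ are bounded in modulus by $H/\tau\le X$. Hence
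\[
|P[a,w,w]|,\ |P[w,w,b]|\le\frac{2X}\tau,\qquad|P[a,w,w,b]|\le\frac{2X}{\tau^2}.
\]
By the mean value theorem for divided differences, there are $w',w''\in[a,b]$ such that
\[
|P'(w)|+|P''(w')|+|P'''(w'')|\le\gm X\tau^{-2}.
\]
The matrix with rows $\Gamma'(w)$, $\Gamma''(w')$, $\Gamma'''(w'')$ is triangular, with diagonal $(1,2,6)$ and bounded entries. For small $\lm_o$, the corresponding matrix for $F^\lm$ thus has a uniformly bounded inverse. We conclude that
\[
|\bb|\le\gm\tau^{-2}\Big(\frac Hh+|\bb|h\Big)
\]
with $\gm\ge1$. Choosing $h=\tau^2/(2\gm)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:2D}]
Suppose that $\mu_0(\Om\setminus J)>0$. Then Proposition~\ref{Prop:scale} provides $\tilde u$ with $j$ as large as we please. For $k\ge0$ set
\[
r_k=2^{-k},\quad\delta_k=\delta(r_k)=2^{-\sigma(j+k)},\quad\tau_k=\delta_k^{\frac1{20}},\quad M_0=j^{-4},\quad M_{k+1}=M_k-\tau_k.
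\]
For large $j$ we have $\sum_k\tau_k\le\frac12j^{-4}$, and hence $M_k\ge\frac12j^{-4}$ for all $k$. We claim that
\begin{equation}\label{Eq:claim}
u_{r_k}\text{ has the gap }M_k\quad\text{ for every }k\ge0.
\end{equation}
For $k=0$ this is Lemma~\ref{Lm:first-gap}. Assume it for some $k$, and write $r$, $\delta$, $\tau$, $M$ for $r_k$, $\delta_k$, $\tau_k$, $M_k$.
Since $\delta\le2^{-\sigma j}$ and $M\ge\frac12j^{-4}$, Lemma~\ref{Lm:phases} applies for large $j$. It provides $\vp$ with $|\bb_\vp|\ge cj^{-4\kappa}$.

We first find a level on each side of the gap at which $g_\vp$ is small. By \eqref{Eq:phases}, $|[u_r\ge M]|>\delta^{1/2}$. So there is $\bar b\in[M,K]$ with
\[
|[M\le u_r<\bar b]|\le\delta^{\frac12}\le|[M\le u_r\le\bar b]|.
\]
By \eqref{Eq:Cheb} and the second inequality, some $b\in[M,\bar b]$ satisfies $g_\vp(b)\le\delta^{1/2}$. By the first inequality, $|[M\le u_r<b]|\le\delta^{1/2}$.
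In the same way we find $a\in[-K,-M]$ with $g_\vp(a)\le\delta^{1/2}$ and $|[a<u_r\le-M]|\le\delta^{1/2}$.

Altogether $|[a<u_r<b]|\le3\delta^{1/2}$. By \eqref{Eq:approx}, there is $\gm\ge2$ such that, with $\varep=\gm\delta^{1/4}$,
\[
|g_\vp-P_\vp|\le\tfrac12\varep\ \text{ on }[a,b],\qquad g_\vp(a),\,g_\vp(b)\le\tfrac12\varep.
\]
Since $g_\vp\ge0$, the function $P_\vp$ satisfies the hypotheses of Lemma~\ref{Lm:cubic}. For large $j$, the lower bound in that lemma is at least $cj^{-4\kappa}\delta^{1/5}\ge3\varep$. Hence $P_\vp\ge2\varep$ on $[a+\tau,b-\tau]$, and so
\[
g_\vp\ge\delta^{\frac14}\quad\text{ on }(-M_{k+1},M_{k+1}).
\]
Now \eqref{Eq:Cheb} gives $|[|u_r|<M_{k+1}]|\le\delta^{3/4}$. After halving the radius,
\[
\big|[|u_{r_{k+1}}|<M_{k+1}]\big|\le2^n\delta_k^{\frac34}\le\delta_{k+1}^{\frac12}
\]
for large $j$. None of the requirements on $j$ depends on $k$, so \eqref{Eq:claim} is proved.

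By \eqref{Eq:claim}, the portion of $B_{r_k}$ in which $|\tilde u|<\frac12j^{-4}$ tends to zero as $k\to\infty$. By \eqref{Eq:a}, however, this inequality holds a.e. in a neighborhood of the origin. This contradiction proves the theorem.
\end{proof}

\begin{remark}\label{Rmk:split}
The assumption $N=2$ was used only in Lemma~\ref{Lm:cubic}. For $N\ge3$ that lemma is false, as the polynomial $(w-a)(w-w_o)^2(b-w)$ with $a<w_o<b$ shows.
It corresponds to a planar shock between $a$ and $b$ which, at a finer scale, consists of two parallel shocks separated by the state $w_o$.
The present argument does not exclude infinitely many successive splittings of this kind.
\end{remark}

\subsection{Arbitrary dimension}\label{S:3:5}
Lemma~\ref{Lm:cubic} will be replaced by \eqref{Eq:d} and the following estimate. If $\lm_o$ is small enough, then for $\lm\le\lm_o$, $M\in(0,1]$ and $P=p_o-\bb\cdot F^\lm$,
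\begin{equation}\label{Eq:Markov}
|\bb|M^n+M\sup_{[-M,M]}|P'|\le\gm\fint_{-M}^M|P|\,\d w.
\end{equation}
Indeed, $P(Mw)=p_o-\sum_ib_iM^iF_i^{\lm M}(w)$, and $F_i^{\lm M}$ is uniformly close to $w^i$ in $C^1([-1,1])$. By the equivalence of norms on polynomials of degree at most $n$, the right-hand side of \eqref{Eq:Markov} controls $\sum_i|b_i|M^i$, which in turn controls the left-hand side.

\begin{proof}[Proof of Theorem~\ref{Thm:ND}]
Since $J\subset\Sigma$, it suffices to show that every point $z$ as in Proposition~\ref{Prop:scale} belongs to $\Sigma$. Take one of the corresponding functions $\tilde u$, with $j$ large. Put $\theta=\sigma/(4n+2\sigma)$, define integers
\[
\ell_0=j,\qquad\ell_{k+1}=\ell_k+\lfloor\theta\ell_k\rfloor,\qquad i_k=\lfloor\sqrt{\ell_k}\rfloor,
\]
and set
\[
r_k=2^{j-\ell_k},\qquad\delta_k=\delta(r_k)=2^{-\sigma\ell_k},\qquad M_k=2^{-i_k}K.
\]
For large $j$, the sequence $\ell_k$ grows geometrically and $M_0\le j^{-4}$. Moreover, as $j\to\infty$,
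\begin{equation}\label{Eq:hierarchy}
\ell_k^3\,\frac{M_{k+1}}{M_k}\to0\quad\text{ and }\quad\frac{\ell_k^3\,\delta_k^{1/4}}{M_k^{\kappa+n}}\to0\qquad\text{uniformly in }k.
\end{equation}

We claim that $u_{r_k}$ has the gap $M_k$ for every $k$. For $k=0$ this follows from Lemma~\ref{Lm:first-gap}. Assume it for some $k$.
By \eqref{Eq:hierarchy}, Lemma~\ref{Lm:phases} applies. The function $\vp$ it provides satisfies $\vp\le\vp_o$ and $|\bb_\vp|\ge cM_k^\kappa$. By \eqref{Eq:approx},
\begin{equation}\label{Eq:approx-2}
|g_\vp-P_\vp|+|g_{\vp_o}-P_{\vp_o}|\le\gm\delta_k^{\frac14}\quad\text{ on }[-M_k,M_k].
\end{equation}
Applying \eqref{Eq:Markov} to $P_\vp$ and using \eqref{Eq:hierarchy}, we get
\begin{equation}\label{Eq:G}
G:=\fint_{-M_k}^{M_k}g_{\vp_o}\,\d w\ge\fint_{-M_k}^{M_k}g_\vp\,\d w\ge\fint_{-M_k}^{M_k}|P_\vp|\,\d w-\gm\delta_k^{\frac14}\ge cM_k^{\kappa+n}.
\end{equation}
By \eqref{Eq:hierarchy}--\eqref{Eq:G}, the mean of $|P_{\vp_o}|$ over $[-M_k,M_k]$ is at most $2G$. Hence \eqref{Eq:Markov} gives $|P_{\vp_o}'|\le\gm G/M_k$ on this interval.

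The superlevel sets of $\vp_o$ are balls centered at the origin. Integrating \eqref{Eq:d} over these balls, with $i=i_k$, we find
\[
g_{\vp_o}(0)\ge(j+i_k)^{-3}G\ge(2\ell_k)^{-3}G.
\]
Therefore, for $|w|<M_{k+1}$, by \eqref{Eq:hierarchy}--\eqref{Eq:G} again,
\[
g_{\vp_o}(w)\ge\frac G{8\ell_k^3}-\gm G\frac{M_{k+1}}{M_k}-\gm\delta_k^{\frac14}\ge\delta_k^{\frac14}.
\]
Now \eqref{Eq:Cheb} gives $|[|u_{r_k}|<M_{k+1}]|\le\delta_k^{3/4}$. By the choice of $\theta$,
\[
\big|[|u_{r_{k+1}}|<M_{k+1}]\big|\le2^{n\theta\ell_k-\frac34\sigma\ell_k}=2^{-\frac12\sigma(1+\theta)\ell_k}\le\delta_{k+1}^{\frac12}.
\]
This proves the claim. In particular, \eqref{Eq:G} holds for every $k$, and it implies
\[
\int_\rr\tilde\mu_w(B_{r_k})\,\d w\ge c\,r_k^NM_k^{\kappa+n+1}\ge c\,r_k^N\,2^{-(\kappa+n+1)\sqrt{j+\log_2(1/r_k)}}.
\]
Keep $j$ and $T$ fixed. By \eqref{Eq:rescale-mu}, the left-hand side is a fixed multiple of $\mu(E_{\lm_j,Tr_k}(z))$, which does not exceed $\mu(B_{Tr_k}(z))$. Letting $k\to\infty$, we conclude that $z\in\Sigma$.
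\end{proof}

\end{document}
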